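\documentclass{amsart}

\usepackage{amsthm,amsfonts,amsmath,amssymb}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmint}{Theorem}
\newtheorem{corint}[thmint]{Corollary}

\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\del}{\partial}
\newcommand{\db}{\bar\partial}
\newcommand{\ol}[1]{\overline{#1}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Cal}{\operatorname{Cal}}
\newcommand{\av}{\operatorname{av}}

\begin{document}

\title[Strict convexity of the K-energy]
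{Holomorphic leaves and strict convexity of the K-energy on Sasakian and K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the K-energy of a compact Sasakian manifold is strictly convex modulo automorphisms: if it is affine along the weak geodesic joining two smooth structures, then the geodesic is smooth and is generated by a transversally holomorphic vector field. The proof also applies to every K\"ahler class on a compact K\"ahler manifold, where it settles the strict convexity conjecture for smooth endpoints. As applications we determine the case of equality in the sub-slope inequality, and obtain the uniqueness of Sasaki-extremal metrics without a deformation argument.
\end{abstract}

\maketitle

\section{Introduction}

Canonical Sasakian metrics, like canonical K\"ahler metrics, are critical points of an energy on an infinite dimensional space. Let $M$ be a compact connected Sasakian manifold, $\cH$ its space of smooth transversal K\"ahler potentials, and $\cM$ the K-energy. Along a smooth geodesic $\phi_t$ in $\cH$, the second derivative of $\cM$ is a positive multiple of the squared $L^2$ norm of $\db\del^\#\dot\phi_t$, where $\del^\#$ is the transversal $(1,0)$ gradient. So $\cM$ is convex along smooth geodesics, and is affine only along those generated by holomorphic vector fields.

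In general two points of $\cH$ are joined only by a weak geodesic. These were constructed by X. X. Chen~\cite{Che00} in the K\"ahler case and by P. Guan and X. Zhang~\cite{GuZh12} in the Sasakian case, and they are of class $C^{1,1}$~\cite{CTW17,Chu21}. Convexity of $\cM$ along them is due to R. Berman and B. Berndtsson~\cite{BeBe17} for K\"ahler manifolds; see also~\cite{CLP16}. For Sasakian manifolds it is the main theorem of C. van Coevering~\cite{vC15}; see also X. Jin and X. Zhang~\cite{JiZh15}. These results say nothing about the case of equality. For that reason the uniqueness theorems in~\cite{BeBe17,CPZ15,vC15} require a perturbation of $\cM$.

The conjecture that $\cM$ is affine only along geodesics generated by holomorphic vector fields is stated, for K\"ahler manifolds, by L. Li~\cite[Conjecture 1.2]{Li22}. Berman~\cite{Ber19} showed that it fails on $\C P^1$ if one endpoint is allowed to be a degenerate $C^{1,1}$ potential. So the question concerns endpoints in $\cH$. Li proved it when both endpoints minimize $\cM$~\cite{Li22}. Under a stronger hypothesis on the approximating $\epsilon$-geodesics, he also proved it when $c_1=0$ or $c_1<0$~\cite{Li21}. To our knowledge the general case has remained open.

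In this article we prove it with no additional hypothesis. Call a weak geodesic $\phi_t$ \emph{holomorphic} if it is a smooth path in $\cH$, the field $\del^\#\dot\phi_0$ is transversally holomorphic, and
\begin{equation}\label{eq:hol-geo}
\gamma_t^*\omega^T_{\phi_t}=\omega^T_{\phi_0},\qquad \dot\phi_t\circ\gamma_t=\dot\phi_0
\end{equation}
for a one-parameter group $\gamma_t$ preserving the Reeb field and the transversal holomorphic structure.

\begin{thmint}\label{thm:main}
Let $M$ be a compact connected Sasakian manifold and let $\phi_t$, $0\le t\le1$, be the weak geodesic joining $\phi_0,\phi_1\in\cH$. Then $\cM(\phi_t)$ is affine on $[0,1]$ if and only if the geodesic is holomorphic. In every other case
\[ \cM(\phi_t)<(1-t)\cM(\phi_0)+t\cM(\phi_1),\qquad 0<t<1. \]
\end{thmint}

The Reeb foliation may be irregular. No line bundle is used in the proof, so it also covers K\"ahler classes which are not rational.

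\begin{thmint}\label{thm:kahler}
The same statement holds for the space of smooth K\"ahler potentials of any compact connected K\"ahler manifold.
\end{thmint}

Theorem~\ref{thm:main} gives rigidity in the sub-slope inequality of~\cite{vC15}. Here $d$ is the Mabuchi distance and $\Cal$ is the Calabi functional.

\begin{corint}\label{cor:slope}
If the weak geodesic joining $\phi_0,\phi_1\in\cH$ is not holomorphic, then
\[ d\cM|_{\phi_0}(\dot\phi_0)<\cM(\phi_1)-\cM(\phi_0)<d\cM|_{\phi_1}(\dot\phi_1). \]
If $\phi_0\neq\phi_1$ and $\cM(\phi_1)-\cM(\phi_0)=-d(\phi_0,\phi_1)\Cal(\phi_0)^{1/2}$, then the geodesic is holomorphic and both endpoints are Sasaki-extremal.
\end{corint}

We also recover the uniqueness theorem of~\cite{vC15}, without the bifurcation argument.

\begin{corint}\label{cor:unique}
Two Sasaki-extremal potentials invariant under the same maximal compact connected group of automorphisms are joined by a holomorphic geodesic.
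\end{corint}

There are two difficulties. The first is that a weak solution of the homogeneous Monge-Amp\`ere equation has no evident foliation by holomorphic curves. Leaves exist for $C^2$ solutions in two variables~\cite{YaYo26}, but at low regularity there may be none~\cite{Duj10}. Weak geodesics can degenerate on open sets~\cite{XiYa26}, and their leaves can branch~\cite{GuSh26}. After some preparation in \S~\ref{sec:geo}, we show in \S~\ref{sec:leaves} that if $\cM$ is affine, then the Monge-Amp\`ere measures are carried by holomorphic graphs over the whole strip. The tool is a reproducing kernel, controlled by the optimal $L^2$ extension theorem of Q. Guan and X. Zhou~\cite{GuZh15}, which separates points and is almost constant in the null direction.

The second difficulty is seen in Berman's example. There the leaves exist, but they move apart and leave a gap. In \S~\ref{sec:along} we compare nearby leaves, and prove that the Levi-Civita connections of the two endpoints have a common holomorphic extension along almost every leaf. This gives a conserved quantity. In \S~\ref{sec:strict} we see that its mean is nonnegative when computed at one endpoint and nonpositive at the other. This closes the gap.

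The smoothness of both endpoints is used in \S~\ref{sec:along}. In particular, we do not decide whether $\cM$ can be affine on a proper subsegment of a non-holomorphic geodesic, since the endpoints of such a subsegment need not lie in $\cH$.

\section{Weak geodesics and the K-energy}\label{sec:geo}

\subsection{Sasakian manifolds}

See~\cite{BoGa08,vC15} for background. Let $M$ have dimension $2m+1$, contact form $\eta$, Reeb field $\xi$, and K\"ahler cone $C(M)=\R_{>0}\times M$ with radial coordinate $r$. With $dd^c=2i\del\db$, the transversal K\"ahler form is $\omega^T=\frac12d\eta=i\del\db\log r$. The space $\cH$ consists of the smooth basic functions $\phi$ with $\omega^T_\phi=\omega^T+dd^c\phi>0$, and $d\mu_\phi=(\omega^T_\phi)^m\wedge\eta$.

We prove Theorems~\ref{thm:main} and~\ref{thm:kahler} together. In the \emph{K\"ahler case}, $M$ has complex dimension $m$, $\omega^T$ is the K\"ahler form, and $\eta$ and the words ``basic'' and ``transversal'' are to be omitted.

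By changing the reference structure we assume $\phi_0=0$. Let $\Sigma=\{\tau=t+is\ |\ 0<t<1\}$. The weak geodesic is a basic function $\phi$ on $\ol\Sigma\times M$, independent of $s$, with
\[ \Theta:=\omega^T+dd^c\phi\ge0,\qquad\Theta^{m+1}=0. \]
It belongs to $C^{1,1}([0,1]\times M)$, by~\cite[Theorem 1.6]{Chu21} in the Sasakian case and~\cite{CTW17} in the K\"ahler case. Write $\mu_t=\mu_{\phi_t}=\rho_t\mu_0$ and
\[ H_j(t)=\int_M\log\frac{d\mu_t}{d\mu_j}\,d\mu_t\ge0,\qquad j=0,1. \]

In a foliation chart let $\ell_0^T$ be the logarithm of the determinant of $\omega^T$, and put $R=-dd^c\ell_0^T$. Then
\[ \cM(\phi_t)=\ol S\,\cE(\phi_t)-\cE^R(\phi_t)+H_0(t), \]
where $d\cE|_\phi=d\mu_\phi$ and $d\cE^R|_\phi=mR\wedge(\omega^T_\phi)^{m-1}\wedge\eta$. On $\cH$ we have $d\cM|_\phi=-(S_\phi-\ol S)d\mu_\phi$, with $S_\phi$ the suitably normalized transversal scalar curvature and $\ol S$ its mean. We put $\Cal(\phi)=\int(S_\phi-\ol S)^2d\mu_\phi$. The function $\cE^R(\phi_t)$ is continuous, and $\cE(\phi_t)$ is affine with slope $\int\dot\phi_t\,d\mu_t$ \cite[\S~3.1]{vC15}.

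We need the convexity theorem together with the statement from which it is derived.

\begin{thm}[{\cite[\S~3]{BeBe17}, \cite[\S~3.3]{vC15}}]\label{thm:conv}
The function $\cM(\phi_t)$ is convex and continuous on $[0,1]$. Fix $k_0\in\N$ with $k_0\omega^T\ge R$, and for $A>0$ put
\[ \Psi_A=\ell_0^T+\max\{\log\rho,\,-k_0\phi-A\},\qquad d_A(t)=\int_M(-k_0\phi_t-A-\log\rho_t)_+\,d\mu_t. \]
Then $T_A=dd^c(\Psi_A\Theta^m)$ is a positive transversal current, and the push-forward of $T_A\wedge\eta$ to $\Sigma$ is $dd^c\bigl(\cM(\phi_t)+d_A(t)\bigr)$.
\end{thm}

\subsection{Affine K-energy}

\emph{From here to the end of \S~\ref{subsec:proof} we assume that $\cM(\phi_t)$ is affine on $[0,1]$.} The dichotomy for $\rho$ in the next lemma is the gap phenomenon of Li~\cite{Li22}.

\begin{lem}\label{lem:gap}
For $j=0,1$ we have $\rho_t\to\rho_j$ in $L^1$ as $t\to j$. There is $c>0$ such that, almost everywhere, either $\rho=0$ or $\rho\ge c$. And $T_A=0$ for all large $A$.
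\end{lem}
\begin{proof}
The functions $H_0$ and $H_1=H_0-\int\log\rho_1\,d\mu_t$ are continuous, and $H_j(j)=0$. Pinsker's inequality gives the first claim. If $A$ is large, then $\log\rho_j>-k_0\phi_j-A$, so $d_A(t)\to0$ as $t\to0,1$ by bounded convergence. But $d_A\ge0$, and $d_A$ is convex as a distribution by Theorem~\ref{thm:conv}. So $d_A=0$ a.e., which gives the dichotomy. The positive current $T_A$ then has zero mass.
\end{proof}

\subsection{Passing to a complex manifold}

We define a complex manifold $Y$ of dimension $n$, a K\"ahler form $\omega_0$ on it, and functions $U$ and $\chi\ge0$ on $[0,1]\times Y$. In the K\"ahler case take $Y=M$, $\omega_0=\omega^T$, $U=2\phi$, and $\chi$ constant. In the Sasakian case take
\[ Y=C(M),\quad\omega_0=i\del\db r^2,\quad\Phi=r^2e^{4\phi},\quad U=\Phi-r^2,\quad\chi=\hat\chi(\Phi), \]
with $0\le\hat\chi\in C_c^\infty(\R_{>0})$ not identically zero. On $\Sigma\times Y$ put $\Omega=\omega_0+i\del\db U$ and $T=\Omega^n$. Let $\omega_t$ be the restriction of $\Omega$ to a fiber.

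In the Sasakian case $\psi=\log\Phi$ satisfies $i\del\db\psi=2\Theta$. So $\Omega=\Phi(2\Theta+i\del\psi\wedge\db\psi)$, and
\begin{equation}\label{eq:cone}
\begin{gathered}
T=n\Phi^n\,i\del\psi\wedge\db\psi\wedge(2\Theta)^m=\tfrac1n\,i\del\db(\Phi^n)\wedge(2\Theta)^m,\\
\omega_t^n=c_n\Phi^n\,\frac{dr}r\wedge d\mu_t .
\end{gathered}
\end{equation}
In particular $d\Phi\wedge T=0$. Thus in both cases $\Omega\ge0$, $\Omega^{n+1}=0$, the forms $\omega_0,\omega_1$ are smooth and K\"ahler, and $\chi$ has compact support with
\[ d\chi\wedge T=0,\qquad\del\db\chi\wedge T=0. \]
The image of $\chi_t\omega_t^n$ on $M$ is a fixed multiple of $\mu_t$. We normalize $\chi$ so that this is a probability measure.

In a chart of $Y$ write $\Omega=i\del\db\Phi$, where $\Phi=\Phi_0+U$ and $\Phi_0$ is a potential of $\omega_0$. On the cone we always take $\Phi_0=r^2$. Set
\[ p=(\Phi_a),\qquad Q=(\Phi_{ab}),\qquad g=(\Phi_{a\bar b}),\qquad\ell=\log\det g, \]
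the derivatives being taken along $Y$. A subscript $j=0,1$ denotes the corresponding smooth quantity at $t=j$.

Let $G$ be the set where $\rho>0$. By Lemma~\ref{lem:gap}, after discarding a null set, $g$ and $g^{-1}$ are bounded on $G$ over compact subsets of $Y$. Define
\[ V=-g^{a\bar b}\Phi_{\tau\bar b}\,\del_a\ \text{ on }G,\qquad V=0\ \text{ off }G,\qquad W=\del_\tau+V. \]
Then $V$ is bounded over compact subsets of $Y$, and $W$ spans the kernel of $\Omega$ a.e. on $G$. Put
\[ Lu=\del\db u(W,\ol W),\qquad d\lambda=\omega_t^n\,dt\,ds. \]
Note that $L\Phi=0$ and $W\chi=L\chi=0$ hold $\lambda$-a.e.

\begin{prop}\label{prop:ident}
For $u,\zeta\in C^{1,1}_{loc}$, with $\zeta$ compactly supported in a chart of $\Sigma\times Y$,
\begin{equation}\label{eq:ident}
\int W\zeta\,d\lambda=0,\qquad\int\zeta Lu\,d\lambda=\int uL\zeta\,d\lambda,\qquad\int\ell\,L\zeta\,d\lambda=0.
\end{equation}
Moreover $g(t,\cdot)\to g_j$ and $Q(t,\cdot)\to Q_j$ in $L^2_{loc}$ as $t\to j$.
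\end{prop}
\begin{proof}
For large $A$ we have $\del\db(\Psi_AT)=0$. In the K\"ahler case this is Lemma~\ref{lem:gap}. In the Sasakian case, wedge $T_A=0$ with local mollifications of $i\del\db(\Phi^n)$ and use (\ref{eq:cone}).

Now $\Psi_A-\Psi_{A+1}$ is the indicator function of the complement of $G$. So the part $T'$ of $T$ outside $G$ is $\del\db$-closed. Since $T'\ge0$ and $T'\wedge d\tau\wedge d\bar\tau=0$, we have $T'\wedge d\tau=0$. Also $T'\wedge\Omega=0$. Hence for $0\le\zeta\in C_c^\infty(\Sigma)$
\[ 0=\int i\del\db(\zeta\chi U)\wedge T'=-\int\zeta\chi\,\omega_0\wedge T'. \]
As $\hat\chi$ was arbitrary, $T'=0$. So $T$ is a constant multiple of the current $\alpha\mapsto\int\alpha(W,\ol W)\,d\lambda$.

The first two identities now follow from $dT=0$. On $G$, the function $\ell$ differs by a pluriharmonic function from $\Psi_A$ in the K\"ahler case, and from $\Psi_A+n\psi$ in the Sasakian case. Since $\psi T$ is closed, the third identity follows.

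As $t\to j$, $g$ is bounded, $g\to g_j$ weakly, and $\det g\to\det g_j$ in $L^1_{loc}$. So the nonnegative function $\frac1n\tr(g_j^{-1}g)-\det(g_j^{-1}g)^{1/n}$ tends to $0$ in $L^1_{loc}$. Therefore $g\to g_j$ in measure, and so in $L^2_{loc}$. The interior $L^2$ estimate for the Laplacian gives the convergence of $Q$.
\end{proof}

Fix finitely many coordinate unit balls $B\Subset Y$, each relatively compact in a chart as above. Fix concentric balls $B_1\Subset\dots\Subset B_5\Subset B$ in each, so that the balls $B_1$ cover the projection of $\supp\chi$ to $Y$. All local bounds refer to these charts.

\section{Existence of holomorphic leaves}\label{sec:leaves}

The object of this section is the following.

\begin{thmint}\label{thm:leaves}
There is a probability measure $\nu$ on a family of uniformly Lipschitz maps $f:\ol\Sigma\to Y$, holomorphic in $\Sigma$, such that $f'(\tau)=V(\tau,f(\tau))$ for a.e. $\tau$, and such that the law of $f(t+is)$ is $\chi_t\omega_t^n$ for every $t+is\in\ol\Sigma$.
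\end{thmint}

We will follow the real and imaginary parts of $W$ around a rectangle in $\Sigma$, and show that the resulting path closes up.

\subsection{Bergman kernels}

Let $K_t$ be the Bergman kernel of $B$ for the weight $e^{-k\Phi(t,\cdot)}$ and Lebesgue measure, and put
\[ \beta_k(t,z)=(\pi/k)^nK_t(z,z)e^{-k\Phi(t,z)}. \]
We use two known results.

\begin{thm}[{\cite[\S~2]{BeBe17}}]\label{thm:berg}
On compact subsets of $B$ the functions $\beta_k$ are bounded uniformly in $k$ and $t$. For each $t$, $\beta_k\to\det g$ in $L^1_{loc}(B)$.
\end{thm}

\begin{thm}[{\cite[Theorem 2.2]{GuZh15}}]\label{thm:GZ}
Let $\varphi$ be plurisubharmonic on $\D\times B$, where $\D$ is the unit disc. Let $c>0$ be a smooth function on $(0,\infty)$ with $c(x)e^{-x}$ decreasing and integrable. Every holomorphic $h\in L^2(B,e^{-\varphi(0,\cdot)})$ has a holomorphic extension $F$ to $\D\times B$ with
\[ \frac1\pi\int_{\D\times B}c(-\log|\sigma|^2)|F|^2e^{-\varphi}\le\int_0^\infty c(x)e^{-x}dx\int_B|h|^2e^{-\varphi(0,\cdot)}. \]
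\end{thm}

From now on $k$ runs through a subsequence along which $\beta_k\to\det g$ a.e. on $[0,1]\times B$, for each $B$. Call $(t,z)\in G$ \emph{regular} if this convergence holds there and $\Phi(t,\cdot)$ has a second order Taylor expansion at $z$. Almost every point of $G$ is regular.

\begin{lem}\label{lem:off}
If $(t,z)$ and $(t,z')$ are regular and $z\ne z'$, then
\[ |K_t(z,z')|^2=o\bigl(K_t(z,z)K_t(z',z')\bigr). \]
\end{lem}
\begin{proof}
Write $\Phi(t,z+x)=2\re P(x)+g(x,\bar x)+o(|x|^2)$ with $P$ a holomorphic polynomial. Apply the mean value inequality to $he^{-kP}$ on $\{g(x,\bar x)<A/k\}$, and let $k\to\infty$ and then $A\to\infty$. For any neighborhood $O$ of $z$ this gives
\[ (\pi/k)^n|h(z)|^2e^{-k\Phi(t,z)}\le(1+o(1))\det g(t,z)\int_O|h|^2e^{-k\Phi}, \]
uniformly over holomorphic $h$. For the unit vector $h=K_t(\cdot,z)/K_t(z,z)^{1/2}$ the left side tends to $\det g(t,z)$. So the mass of this vector concentrates at $z$. The same holds at $z'$, and the two vectors are asymptotically orthogonal.
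\end{proof}

\subsection{The local estimate}

We write $\frac12D$ for the disc concentric with $D$ of half the radius.

\begin{prop}\label{prop:local}
There is a constant $C$ with the following property. Let $D\Subset\Sigma$ be a disc of sufficiently small radius $\epsilon$. Then there are $C^1$ maps $P_k$ from $D\times B$ to the Hermitian Hilbert-Schmidt operators on a Hilbert space, and measurable functions $v_k$ on $(D\times B)\cap G$, such that
\begin{equation}\label{eq:local}
\limsup_{k\to\infty}\int_{\frac12D\times B_1}\bigl(\|WP_k\|^2+\epsilon^{-2}|v_k|\bigr)\,d\lambda\le C\epsilon^3.
\end{equation}
Moreover, if $\tau\in\frac12D$ and $(\tau,z)\ne(\tau,z')$ are regular, then for all large $k$
\begin{equation}\label{eq:separate}
\|P_k(\tau,z)-P_k(\tau,z')\|\ge1\quad\text{or}\quad\max\{v_k(\tau,z),v_k(\tau,z')\}>\tfrac1{100}.
\end{equation}
\end{prop}
\begin{proof}
Rescale $D$ to $\D$, with coordinate $\sigma$. In this proof $W=\del_\sigma+\epsilon V$, and $L,\lambda$ are rescaled accordingly, so (\ref{eq:ident}) still holds. Put $\delta=\epsilon^4$. Constants $C$ are independent of $k$, $\epsilon$ and $D$, and $\av$ denotes an average.

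Let $\cA$ be the Hardy space of $\D$ with values in the Bergman space of $B$, with the norm
\[ \|F\|^2=\av_{\del\D}n_F+\delta\av_{\D}n_F,\qquad n_F(\sigma)=\int_B|F(\sigma,\cdot)|^2e^{-k\Phi(\sigma,\cdot)}. \]
Let $K_\cA$ be its reproducing kernel. Multiplication by $\sigma$ is a contraction of $\cA$. Therefore
\[ \tilde K(\sigma,z;\sigma',z')=(1-\sigma\ol{\sigma'})K_\cA(\sigma,z;\sigma',z') \]
is a positive semidefinite kernel. Put
\[ b=(\pi/k)^n\tilde K(\sigma,z;\sigma,z)e^{-k\Phi},\qquad v=v_k=\log(b+\delta)-\ell. \]

\emph{Step 1. Let $\alpha(a)=1+2\delta/(1-|a|)$. On the fiber over $a\in\D$, the kernel $\tilde K-\alpha(a)^{-1}K_a$ is positive semidefinite.} Here $K_a$ is the Bergman kernel of that fiber.

Let $h$ be a unit vector of the Bergman space over $\sigma=0$, and let $\delta'>0$. Theorem~\ref{thm:GZ} with $c(x)=(l+1)e^{-lx}+\delta'$ gives extensions $F_l$ with
\[ \av_\D\bigl((l+1)|\sigma|^{2l}n_{F_l}\bigr)+\delta'\av_\D n_{F_l}\le1+\delta'. \]
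Choose radii $\varrho_l\to1$ at which the circular mean of $n_{F_l}$ exceeds the first term by at most $o(1)$. A weak limit $F\in\cA$ of $F_l(\varrho_l\sigma,z)$ extends $h$, and satisfies $\av_{\del\D}n_F+\delta'\av_\D n_F\le1+\delta'$.

Apply this in the coordinate $\mathsf m=(\sigma-a)/(1-\bar a\sigma)$, with $\delta'=2\delta/(1-|a|)$. A unit vector $h$ over $a$ then has an extension $F$ with
\[ \av_{\del\D}(|\mathsf m'|n_F)+\delta'\av_\D(|\mathsf m'|^2n_F)\le\alpha(a). \]
The function $\tilde F=F\cdot(1-|a|^2)/(1-\bar a\sigma)$ also extends $h$, and $n_{\tilde F}=(1-|a|^2)|\mathsf m'|n_F$. Since $\delta'|\mathsf m'|\ge\delta$, we get $\|\tilde F\|^2\le(1-|a|^2)\alpha(a)$. The claim follows by comparing, in the two Hilbert spaces, the norms of linear combinations of point evaluations.

\emph{Step 2. For fixed $k$, $b\le(1+o(1))\beta_k$ uniformly as $|\sigma|\to1$.}

Let $\mathsf P_a$ be the Poisson kernel. The logarithm of the norm of $F(\sigma,\cdot)$, taken with the fixed weight over $a$, is subharmonic in $\sigma$. Since $\Phi$ is Lipschitz,
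\[ \log n_F(a)\le\av_{\del\D}(\mathsf P_a\log n_F)+Ck\av_{\del\D}(\mathsf P_a|\sigma-a|). \]
The last term tends to $0$ as $|a|\to1$. By Jensen's inequality the first is at most
\[ \log\av_{\del\D}n_F+\av_{\del\D}(\mathsf P_a\log\mathsf P_a)=\log\av_{\del\D}n_F-\log(1-|a|^2). \]
So $(1-|a|^2)n_F(a)\le(1+o(1))\|F\|^2$, which gives the claim.

\emph{Step 3. On $\supp\lambda\cap(\D\times B_5)$ we have $b\le C\delta^{-1}(1-|\sigma|)^{-2}$.}

Fix $0\le\theta\in C_c^\infty(B)$ equal to $1$ on $B_5$. For $F\in\cA$ put $u=\theta k^{-n/2}|F|e^{-k\Phi/2}$. Recall that $L\Phi=0$ and $|d\theta|^2\le C\theta$. Theorem~\ref{thm:berg} gives $u\le C_1\sqrt{n_F}$ and, where $u>0$,
\[ Lu\ge uL\log u=uL\log\theta\ge-C_1\sqrt{n_F}\qquad\lambda\text{-a.e.} \]
Given $a\in\D$, let $d=1-|a|$. Choose a disc $D'$ centered at $a$, of radius between $d/2$ and $3d/4$, with $\av_{\del D'}n_F\le Cd^{-2}\av_\D n_F$. Let $y(\sigma)$ solve
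\[ y_{\sigma\bar\sigma}=-C_1\sqrt{n_F}\ \text{ in }D',\qquad y=C_1\sqrt{n_F}\ \text{ on }\del D'. \]
Then $y\ge0$. Since the Green function is in $L^2$, $y(a)^2\le Cd^{-2}\av_\D n_F$.

For $h>0$ the function $\tilde u=(u-y-h)_+^3$ is $C^{1,1}$, has compact support in $D'\times B$, and satisfies $L\tilde u\ge0$. By (\ref{eq:ident}),
\[ 0\le\int(1-|\sigma|^2)L\tilde u\,d\lambda=-\int\tilde u\,d\lambda. \]
Thus $u\le y$ on $\supp\lambda$. Since $\av_\D n_F\le\delta^{-1}\|F\|^2$, the claim follows.

\emph{Step 4. The integral estimate.}

By Step 3, $\int_{\D\times B_5}|v|\,d\lambda\le C\log(1/\delta)$. By Step 1, $b\ge\beta_k/\alpha$, and $v\ge\log\delta-C$. Hence
\begin{equation}\label{eq:vminus}
\limsup_k\int_{\D\times B_5}v_-\,d\lambda\le C\av_\D\log\alpha\le C\delta\log(1/\delta).
\end{equation}
Let $\vartheta=b/(b+\delta)$. Since $L\log b=L\log\tilde K\ge0$,
\begin{equation}\label{eq:E}
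E:=L\log(b+\delta)=\vartheta L\log\tilde K+\vartheta(1-\vartheta)|W\log b|^2\ge0.
\end{equation}
The last two identities in (\ref{eq:ident}) give $\int\zeta E\,d\lambda=\int vL\zeta\,d\lambda$.

For $1\le l\le4$ take $\zeta=\kappa_h(\sigma)\theta_l(z)$. Here $\theta_l\in C_c^\infty(B_{l+1})$ has values in $[0,1]$ and equals $1$ on $B_l$, and $\kappa_h$ is the average of $(\varrho^2-|\sigma|^2)_+$ over $1-2h\le\varrho\le1-h$. Then
\[ L\zeta=(a_h-1)\theta_l+O(\epsilon), \]
where the error is supported in $\D\times B_{l+1}$, and $0\le a_h(\sigma)\le C/h$ is supported in $\{|\sigma|\ge1-2h\}$.

The function $J_k=\int_{B_5}(\log(\beta_k+\delta)-\ell)_+\,\omega_t^n$ is uniformly bounded and depends only on $\re\sigma$. So its circular means are continuous in the radius. Also $\limsup_kJ_k\le C\delta$ for a.e. value of $\re\sigma$. Letting $h\to0$ and using Step 2, we get
\[ \int\theta_l\bigl((1-|\sigma|^2)E+v\bigr)d\lambda\le C\av_{\del\D}J_k+C\epsilon\int_{\D\times B_{l+1}}|v|\,d\lambda. \]
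Together with (\ref{eq:vminus}) this gives
\begin{multline*}
\limsup_k\int_{\D\times B_l}\bigl((1-|\sigma|^2)E+|v|\bigr)d\lambda\\
\le C\delta\log(1/\delta)+C\epsilon\limsup_k\int_{\D\times B_{l+1}}|v|\,d\lambda.
\end{multline*}
Use this for $l=4,3,2,1$. For $l=1$ the left side is then at most
\[ C(\delta+\epsilon^4)\log(1/\delta)\le C\epsilon^3. \]

\emph{Step 5. The maps $P_k$.}

Write $\tilde K(x;x')=\langle\Psi(x),\Psi(x')\rangle$ with $\Psi$ a holomorphic map into a Hilbert space. By Step 1, $\Psi$ does not vanish. Let $\Pi$ be the orthogonal projection onto $\C\Psi$, and put $P_k=\vartheta\Pi$. The operator $W\Pi$ is orthogonal to $\Pi$, and
\[ \|W\Pi\|^2=|(1-\Pi)W\Psi|^2/|\Psi|^2=L\log\tilde K. \]
Also $W\vartheta=\vartheta(1-\vartheta)W\log b$. So $\|WP_k\|^2\le E$ by (\ref{eq:E}). Undoing the rescaling, Step 4 gives (\ref{eq:local}).

Finally suppose $|\sigma|\le\frac12$, and $v_k\le\frac1{100}$ at the regular points $(\sigma,z)\neq(\sigma,z')$. At both points $\beta_k/(1+4\delta)\le b\le e^{1/100}\det g$. So for small $\epsilon$ and large $k$, we have $\vartheta\ge\frac9{10}$ there, and the positive semidefinite kernel of Step 1 has diagonal values at most $\frac1{50}\tilde K$. The Cauchy-Schwarz inequality and Lemma~\ref{lem:off} give $\langle\Pi(\sigma,z),\Pi(\sigma,z')\rangle\le(\frac1{50}+o(1))^2$. This proves (\ref{eq:separate}).
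\end{proof}

\subsection{Construction of the leaves}

We now prove Theorem~\ref{thm:leaves}. We use the superposition principle~\cite[Theorem 8.2.1]{AGS08}: a weakly continuous path of probability measures solving the continuity equation of a bounded Borel vector field is the family of marginals of a probability measure on integral curves of that field. It applies on $Y$ after an embedding in Euclidean space.

We have $\int\chi W\zeta\,d\lambda=0$ for all test functions $\zeta$. The real part says that $\chi_t\omega_t^n$ solves the continuity equation of $V+\ol V$. This gives a measure on \emph{horizontal} curves $x(t)$. The imaginary part says that $\chi_t\omega_t^n\,dt$ is a stationary solution for the field $i(V-\ol V)$ on $[0,1]\times Y$. This gives, for a.e. $t$ and measurably in $t$, a measure on \emph{vertical} curves $y(s)$, $s\in\R$, all of whose marginals are $\chi_t\omega_t^n$. All these curves are uniformly Lipschitz.

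Fix a base point $t_0+is_0$. By disintegration we choose random curves as follows. First choose a horizontal curve $x_{s_0}$, and a vertical curve $y_{t_0}$ at time $t_0$, with $x_{s_0}(t_0)=y_{t_0}(s_0)$. Then for $s\ne s_0$ choose a horizontal curve $x_s$ with $x_s(t_0)=y_{t_0}(s)$. For a.e. $t\ne t_0$ choose a vertical curve $y_t$ at time $t$ with $y_t(s_0)=x_{s_0}(t)$. Sampling these conditional measures with a single independent uniform random variable makes the choices jointly measurable. Each curve has the law described above, and this is all that we use about their joint law. We claim that for a.e. base point and a.e. $t+is$,
\begin{equation}\label{eq:commute}
x_s(t)=y_t(s)\quad\text{almost surely.}
\end{equation}

Let $t_0+is_0$ and $t+is$ range over a compact rectangle in $\Sigma$, on which the constants may now depend. Divide the rectangle with these opposite corners into $N^2$ equal cells. Take $\epsilon=C_0/N$ with $C_0$ large. Take $O(\epsilon^{-2})$ discs $D$ of radius $\epsilon$, independent of the corners, such that every cell lies in some $\frac12D$. Put
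\[ h_k(\tau)=\sum_{D,B}\mathbf 1_{\frac12D}(\tau)\int_{B_1}\bigl(\|WP_k\|^2+\epsilon^{-2}|v_k|\bigr)\,\omega_t^n. \]
By (\ref{eq:local}), $\limsup_k\int_\Sigma h_k\le C\epsilon$.

Suppose $x_s(t)\ne y_t(s)$. The horizontal and vertical curves agree along the two sides through the base point. So there is a cell where they agree at three corners and disagree at the fourth corner $\tau$. For large $N$, the four arcs over its boundary form a path in a single ball $B_1$, joining two distinct points $z,z'$ over $\tau$. For a.e. choice of corners these points are almost surely regular.

By (\ref{eq:separate}), for all large $k$ one of two things happens. Either the image under $P_k$ of one of the four arcs has length at least $\frac14$, or $v_k>\frac1{100}$ at $z$ or $z'$. The speed of $P_k$ along an arc is at most $2\|WP_k\|$, and the marginals of the arcs are at most $C\omega_t^n$. The Cauchy-Schwarz and Chebyshev inequalities and Fatou's lemma therefore give
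\[ \operatorname{Prob}\bigl(x_s(t)\ne y_t(s)\bigr)\le e_N:=C\liminf_k\Bigl(\epsilon\int_{\text{grid lines}}h_k\,|d\tau|+\epsilon^2\sum_{\text{vertices}}h_k\Bigr). \]

Now integrate over the corners. Each grid coordinate, such as $(1-l/N)t_0+(l/N)t$, is distributed with bounded density. There are $O(\epsilon^{-1})$ lines and $O(\epsilon^{-2})$ vertices. So by Fatou's lemma the integral of $e_N$ is at most $C\epsilon$. Thus $\liminf_Ne_N=0$ for a.e. pair of corners, which proves (\ref{eq:commute}).

Fix a base point for which (\ref{eq:commute}) holds at a.e. $t+is$. Almost surely, $f(t+is):=x_s(t)$ equals $y_t(s)$ a.e. So its distributional derivatives are $\del_tf=V+\ol V$ and $\del_sf=i(V-\ol V)$, evaluated at $(t,f)$. Hence $f$ has a Lipschitz representative, which is holomorphic with $f'=V$. Let $\nu$ be its law. The marginals are as claimed for a.e. $\tau$, and so for every $\tau$ by continuity. This proves Theorem~\ref{thm:leaves}.

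\section{Geometry along the leaves}\label{sec:along}

\subsection{Flatness and boundary regularity}

By Theorem~\ref{thm:leaves}, almost every graph meets a given $\lambda$-null set only over a null set of $\tau$. So $p,Q,g,\ell$ restrict to almost every leaf. We denote the restrictions by the same letters, and use smooth representatives when they exist.

Under a change of chart $z=z(\tilde z)$ and of potential $\tilde\Phi=\Phi+2\re h$, with $h$ holomorphic,
\begin{equation}\label{eq:trans}
\tilde p_a=p_cz^c_a+h_a,\qquad\tilde Q_{ab}=Q_{cd}z^c_az^d_b+p_cz^c_{ab}+h_{ab}.
\end{equation}
The first rule defines the holomorphic affine bundle $\cW\to Y$ of Semmes and Donaldson~\cite{Sem92,Don02}. The graphs $\Lambda_j=\{p=p_j(z)\}$, $j=0,1$, are smooth totally real submanifolds of $\cW$ of maximal dimension. Each leaf lifts to $\hat f=(f,p):\ol\Sigma\to\cW$.

For smooth solutions the curvature of $g$ along a leaf is seminegative~\cite{BeBu79}; this was applied to the K-energy in~\cite{ChTi08}. The next proof starts from a weak form of this fact.

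\begin{prop}\label{prop:flat}
There is a Borel set $\cL$ of full $\nu$-measure such that for $f\in\cL$:
\begin{enumerate}
\item[(i)] $p$ and $Q$ are holomorphic along $f$, and $\dot\phi$ is constant along $f$.
\item[(ii)] $f^*TY$ has a holomorphic frame $e$ with $e^{\mathsf T}g\bar e=I$. In particular $\ell$ is harmonic.
\item[(iii)] $f,p,Q,e,e^{-1}$ are smooth on $\ol\Sigma$, with bounds on all derivatives independent of $f$ and $\tau$. On $t=j$ we have $p=p_j\circ f$, $Q=Q_j\circ f$ and $g=g_j\circ f$.
\end{enumerate}
\end{prop}
\begin{proof}
Since $W$ lies in the kernel of $\Omega$, we have $\ol Wp=0$ and $\ol W\Phi_\tau=0$. So the Lipschitz functions $p$ and $\Phi_\tau$ are holomorphic along a.e. leaf, and $\Phi$ is harmonic along it. As $\Phi_\tau=\dot U/2$ is real, it is constant. On the cone $\Phi$ is constant as well, since $W\Phi=0$. In both cases $\dot\phi$ is constant.

Let $\zeta(\tau)$ be a local holomorphic map to $\C^n$. The functions
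\[ h^{-2}\bigl(\Phi(\tau,f+h\zeta)-\Phi(\tau,f)-2h\re(p\cdot\zeta)\bigr),\qquad h>0, \]
are subharmonic and uniformly bounded. Letting $h\to0$ shows that
\begin{equation}\label{eq:sub}
g(\zeta,\bar\zeta)+\re Q(\zeta,\zeta)\quad\text{is subharmonic as a distribution.}
\end{equation}
Adding the same expression for $i\zeta$, we see that $g(\zeta,\bar\zeta)$ is subharmonic. It is bounded, so $g\in W^{1,2}_{loc}$.

The mollifications $g^\epsilon$ of $g$ in $\tau$ have the same subharmonicity property. That is, $\del_{\bar\tau}(\del_\tau g^\epsilon\,(g^\epsilon)^{-1})$ is semipositive with respect to $g^\epsilon$. Its trace is $\del_\tau\del_{\bar\tau}\log\det g^\epsilon$. So $\ell$ is subharmonic along $f$, and its Riesz measure $\ell_{\tau\bar\tau}$ is independent of the chart. For a test function $\theta\ge0$ in a chart of $\Sigma\times Y$, (\ref{eq:ident}) gives
\[ \int\bigl\langle\ell_{\tau\bar\tau},\theta(\tau,f(\tau))\bigr\rangle\,d\nu(f)=\int\ell\,\chi L\theta\,d\lambda=\int\ell\,L(\chi\theta)\,d\lambda=0. \]
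So $\ell$ is harmonic along a.e. leaf. The traces above, and hence the curvatures themselves, then tend to $0$ in $L^1_{loc}$. Thus $\del_\tau g\,g^{-1}$ is holomorphic, and $g$ is a smooth flat metric on $f^*TY$. Since $\Sigma$ is simply connected, we get (ii).

Express (\ref{eq:sub}) in the frame $e$. Constant $\zeta$ and $i\zeta$ show that $Q$ is harmonic. Then $\zeta=a+(\tau-\tau_0)b$ gives $|b|^2+2\re Q_{\bar\tau}(a,b)\ge0$ at $\tau_0$, for all $a,b\in\C^n$. So $Q_{\bar\tau}=0$, which completes (i).

The maps $\hat f$ are holomorphic and uniformly Lipschitz, lie in a fixed compact set, and have boundary on $\Lambda_0$ and $\Lambda_1$. Boundary regularity for totally real boundary conditions~\cite[Appendix B.4]{McSa12} gives the bounds for $f$ and $p$.

The holomorphic functions $Q,e,e^{-1}$ are uniformly bounded, so they have boundary values a.e. Choose a generic sequence $t_l\to j$ along which the $L^2$ errors in Proposition~\ref{prop:ident} are summable. The marginals of $\nu$ have bounded density. So for a.e. $(f,s)$ we have $Q(t_l+is)\to Q_j(f(j+is))$ and $g(t_l+is)\to g_j(f(j+is))$. This identifies the boundary values, and gives the bounds for $Q$.

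For $e$, take a smooth simply connected domain in $\Sigma$, of fixed small size and shape, whose boundary contains a segment of $\{t=j\}$. On its boundary factor $g_j\circ f=a^{\mathsf T}\bar a$, with $a$ holomorphic, invertible, and smooth up to the boundary~\cite[Theorem 8.1.1]{PrSe86}. The bounds on $a^{\pm1}$ are uniform, since the data range over a compact subset of $C^\infty$. Now $ae$ is bounded with bounded inverse, and is unitary a.e. on the segment. So it extends across the segment by Schwarz reflection. The Cauchy estimates finish the proof.
\end{proof}

\subsection{Nearby leaves}

Because the strip is not compact, we need to control how fast two leaves can separate. We use the logarithmic convexity method of Agmon and Nirenberg~\cite{AgNi67}.

For $f\in\cL$ define a holomorphic frame $\mathsf E$ of $\hat f^*T\cW$ by
\begin{equation}\label{eq:frame}
\mathsf E(w',w'')=\bigl(ea,\ Qea+(e^{\mathsf T})^{-1}b\bigr),\qquad a=w'+iw'',\quad b=w'-iw'',
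\end{equation}
for $w=(w',w'')\in\C^n\times\C^n$. By (\ref{eq:trans}) it is independent of the chart. The vector $w$ is real exactly when $b=\bar a$. So
\begin{equation}\label{eq:real}
\mathsf E(\R^{2n})=\{(\zeta,\,Q\zeta+g\bar\zeta)\ |\ \zeta\in\C^n\}.
\end{equation}
On $t=j$ this is the tangent space of $\Lambda_j$.

Choose a smooth family of Riemannian metrics on $\cW$, indexed by $t\in[0,1]$, with $\Lambda_j$ totally geodesic for $t=j$. Given a second leaf $f_1\in\cL$, let $d(\tau)$ be the distance from $\hat f(\tau)$ to $\hat f_1(\tau)$. Fix a small $\epsilon_0>0$. Where $d<2\epsilon_0$, write $\hat f_1=\exp^t_{\hat f}(\mathsf Ew)$. Then $|w|$ is comparable to $d$, $w$ is real on $\del\Sigma$, and $w$ is uniformly bounded in $C^2$.

In holomorphic coordinates $\hat f_1=\hat f+\mathsf Ew+\mathsf R(\tau,w)$, where $\mathsf R$ is smooth with uniform bounds and vanishes to second order at $w=0$. Applying $\del_{\bar\tau}$ gives
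\begin{equation}\label{eq:dbar}
|w_{\bar\tau}|\le C|w|\,(|w|+|dw|).
\end{equation}

\begin{lem}\label{lem:growth}
Let $\varrho=(\int_0^1d(t)^2dt)^{1/2}$. Then $d(t+is)\le C\varrho e^{C|s|}$ on $\ol\Sigma$, with $C$ independent of $f,f_1\in\cL$. If $f_1\to f$ locally uniformly with $\varrho\ne0$, then a subsequence of $w/\varrho$ converges locally uniformly on $\ol\Sigma$ to a holomorphic map which is not identically zero.
\end{lem}
\begin{proof}
Let $\cS=\{s\ |\ \max_td(t+is)\le\epsilon_0\}$. Use the real inner product of $L^2([0,1],\C^{2n})$. The operator $A=i\del_t$ is symmetric on functions with real boundary values. For $s\in\cS$ put $I=\|w\|^2$ and, where $I>0$, $N=\langle Aw,w\rangle/I$.

Interpolation with the $C^2$ bound gives $\sup_t(|w|+|w_t|)\le CI^{1/5}$, and (\ref{eq:dbar}) gives $|w_s|\le|w_t|+C|w|$. So by (\ref{eq:dbar}) again, $w_s=Aw+h$ with $\|h\|\le CI^{1/5}\|w\|$. Hence
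\begin{gather*}
|(\log I)'-2N|\le C,\\
N'=\frac2I\bigl(\|Aw-Nw\|^2+\langle Aw-Nw,h\rangle\bigr)\ge-CI^{2/5}.
\end{gather*}

We claim that $|N|\le K$ for a uniform constant $K$. Suppose $N(s_0)>K$. Let $[s_0,s_1)\subset\cS$ be the maximal interval on which $I>0$ and $N>K/2$. If $K$ is large, then $I'\ge I$ there. Since $I$ is bounded, $s_1<\infty$ and $\int_{s_0}^{s_1}I^{2/5}ds\le C$. So $N(s_1)\ge K-C>K/2$, and therefore $\max_td(t+is_1)=\epsilon_0$. But then the Lipschitz bound gives $I(s_1)\ge1/C$ and $|N(s_1)|\le C$. This is a contradiction for large $K$. The case $N<-K$ is symmetric.

Thus $|(\log I)'|\le C$ wherever $I>0$. It follows that
\[ \int_0^1d(t+is)^2dt\le C\varrho^2e^{C|s|} \]
on the component of $\cS$ containing $0$. Outside that component, or if $0\notin\cS$, the right side is bounded below. Since $d$ is bounded, the inequality holds for all $s$.

Where $\varrho e^{C|s|}$ is small, $w$ is defined on $[0,1]\times[s-1,s+1]$. It extends across the boundary by reflection, and the extension satisfies $|w_{\bar\tau}|\le C|w|$. Interior estimates bound its $W^{1,4}$ norm, and so a H\"older norm, by its $L^2$ norm. This gives the pointwise bound and the compactness. The limit is holomorphic by (\ref{eq:dbar}), and it is nonzero on $s=0$ by the definition of $\varrho$.
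\end{proof}

\subsection{A conserved quantity}

We now differentiate, across the leaves, the statement that $Q$ is holomorphic. Let $\Gamma_j$ denote the Christoffel symbols of $\omega_j$.

\begin{prop}\label{prop:conn}
For $\nu$-a.e. $f$ there are holomorphic functions $\Gamma^c_{ab}(\tau)$, defined in each chart along $f$, which transform as Christoffel symbols. They are continuous on $\ol\Sigma$, are $O(e^{s^2})$, and equal $\Gamma_j\circ f$ on $t=j$.
\end{prop}
\begin{proof}
Let $\cU$ run through a countable base of $\cL$ for the topology of locally uniform convergence. The law of $f(0)$ is absolutely continuous. So for a.e. $f$, and every $\cU$ containing $f$, the point $f(0)$ is a density point of $\{f_1(0)\ |\ f_1\in\cU\}$. Fix such an $f$, for which also $p(t,\cdot)$ is differentiable at $f(\tau)$ for a.e. $\tau$.

Let $0\ne a\in\C^n$. By density there are $f_k\in\cL$ with $f_k\to f$, such that $f_k(0)\ne f(0)$ approaches $f(0)$ in the direction $e(0)a$. By Lemma~\ref{lem:growth} we may assume $w_k/\varrho_k\to w_\infty\not\equiv0$. Then in charts
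\[ (\hat f_k-\hat f)/\varrho_k\to(\delta z,\delta p)=\mathsf Ew_\infty. \]
Differentiability of $p$ gives $\delta p=Q\,\delta z+g\,\ol{\delta z}$ for a.e. $\tau$. By (\ref{eq:real}) the holomorphic map $w_\infty$ is real, and hence constant. After multiplying $\varrho_k$ by a positive constant, we therefore have
\begin{equation}\label{eq:jacobi}
\delta z=ea,\qquad\delta p=Qea+(e^{\mathsf T})^{-1}\bar a.
\end{equation}

Next we bound the difference between $Q$ along $f_k$ and $Q$ along $f$. Define $s_k\to\infty$ by $C\varrho_ke^{Cs_k}=\epsilon_0$, with $C$ as in Lemma~\ref{lem:growth}. For $|s|\le s_k$ the two leaves lie locally in common charts. In each chart the difference is a holomorphic section of $\operatorname{Sym}^2f^*T^*Y$. By (\ref{eq:trans}), the sections given by two charts differ by $O(d)$.

Patch these sections with a partition of unity on $\ol\Sigma$ having bounded derivatives. The result $\Xi_k$, written in the frame $e$, satisfies
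\[ |\del_{\bar\tau}\Xi_k|\le C\varrho_ke^{C|s|}. \]
The same bound holds for $|\Xi_k|$ on the boundary of the rectangle $\{|s|\le s_k\}$. On $t=j$ this is because $Q_j$ is smooth, and on $s=\pm s_k$ it is because $Q$ is bounded. The Cauchy transform of $e^{\tau^2}\del_{\bar\tau}\Xi_k$ over the rectangle is $O(\varrho_k)$. Subtracting it from $e^{\tau^2}\Xi_k$ and using the maximum principle, we get $|\Xi_k|\le C\varrho_ke^{s^2}$.

So along a subsequence the differences divided by $\varrho_k$ converge, in each chart, to a holomorphic function $\delta Q=O(e^{s^2})$. On $t=j$ the convergence is locally uniform, with the smooth limit
\[ \delta Q_{bc}=\Phi_{bcd}\,\delta z^d+\Phi_{bc\bar d}\,\ol{\delta z^d}. \]
Thus $\delta Q$ is continuous on $\ol\Sigma$ with these boundary values.

Let $J^a=(\delta z,\delta p,\delta Q)$, and form $\frac12(J^a+iJ^{ia})$. By (\ref{eq:jacobi}) it equals $(0,\pi,\kappa)$, where $\pi=(e^{\mathsf T})^{-1}\bar a=g\,\ol{ea}$ and $\kappa$ is holomorphic. On $t=j$,
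\[ \kappa_{bc}=\Phi_{bc\bar d}\,\ol{(ea)^d}=(\Gamma_j)^d_{bc}\pi_d. \]
The triples $J^a$ transform by the linearization of (\ref{eq:trans}), which is complex linear. Since the first component of $(0,\pi,\kappa)$ vanishes,
\[ \tilde\pi_b=\pi_dz^d_b,\qquad\tilde\kappa_{bc}=\kappa_{dl}z^d_bz^l_c+\pi_dz^d_{bc}. \]
As $a$ runs through the standard basis, $\pi$ runs through the frame dual to $e$. The equations $\kappa_{bc}=\Gamma^d_{bc}\pi_d$ then define $\Gamma$, and it has all the stated properties.
\end{proof}

\begin{prop}\label{prop:q}
For $\nu$-a.e. $f$ there is a real number $q_f$ such that, along $f$,
\[ \log\frac{\omega_t^n}{\omega_j^n}=2q_f\,(t-j)+O(|t-j|^2),\qquad j=0,1. \]
Both $q_f$ and the implied constant are bounded independently of $f$ and $s$.
\end{prop}
\begin{proof}
Along $f$ define
\[ q=\del_\tau\ell-\Gamma^b_{bc}\,(f')^c. \]
Under a change of chart both terms change by $\del_\tau\log\det(z^c_b)$. So $q$ is a well defined function on $\ol\Sigma$. It is holomorphic, since $\ell$ is harmonic.

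On $t=j$ we have $(\Gamma_j)^b_{bc}=\del_c\ell_j$, and $\ell-\ell_j\circ f$ vanishes there. Hence
\[ q=\del_\tau(\ell-\ell_j\circ f)=\tfrac12\del_t(\ell-\ell_j\circ f)\qquad\text{on }t=j. \]
So $q$ is real and uniformly bounded on $\del\Sigma$. Since $q=O(e^{s^2})$, it is bounded by the Phragm\'en-Lindel\"of principle. Then its imaginary part vanishes, and $q$ is a constant $q_f$. Taylor's formula and Proposition~\ref{prop:flat}(iii) finish the proof.
\end{proof}

\section{Strict convexity and uniqueness}\label{sec:strict}

\subsection{The holomorphic vector field}\label{subsec:proof}

In this subsection limits in $t$ are taken through a set of full measure.

\begin{lem}\label{lem:nogap}
As $t\to0$ we have $\mu_0\{\rho_t=0\}=o(t)$.
\end{lem}
\begin{proof}
Integrate Proposition~\ref{prop:q} with respect to $\nu$ and over $0\le s\le1$. This gives
\[ \int_Y\log\frac{\omega_t^n}{\omega_j^n}\,\chi_t\omega_t^n=2(t-j)\int q_f\,d\nu+O(|t-j|^2). \]
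In the K\"ahler case the left side is a fixed positive multiple of $H_j(t)$. In the Sasakian case, by (\ref{eq:cone}), it is a fixed positive multiple of
\[ H_j(t)+4n\int_M(\phi_t-\phi_j)\,d\mu_t. \]
The last integral is $(t-j)\int\dot\phi_j\,d\mu_j+o(|t-j|)$. The coefficient is the slope of $\cE$, so it does not depend on $j$.

In both cases there is thus a single number $b$ with
\[ H_0(t)=bt+o(t),\qquad H_1(t)=-b(1-t)+o(1-t). \]
Both entropies are nonnegative, so $b=0$. Finally
\[ \mu_0\{\rho_t=0\}\le\int_M(\rho_t\log\rho_t-\rho_t+1)\,d\mu_0=H_0(t).\qedhere \]
\end{proof}

\begin{prop}\label{prop:final}
The geodesic $\phi_t$ is holomorphic.
\end{prop}
\begin{proof}
Consider the vector fields
\[ Z_t=-\frac1{2t}\,g_0^{a\bar b}\,U_{\bar b}(t,\cdot)\,\del_a \]
on $Y$. Since $U$ is $C^{1,1}$ and vanishes at $t=0$, they are locally uniformly bounded. They converge weakly to $Z=-\frac12g_0^{a\bar b}\dot U_{\bar b}(0,\cdot)\del_a$. The tensor $\db Z_t$ is obtained from $-\frac1{2t}\mathsf H$ by raising an index, where
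\[ \mathsf H=Q-Q_0-\Gamma_0\cdot(p-p_0) \]
is the $(2,0)$ Hessian of $U$ with respect to $\omega_0$.

Along a leaf $f\in\cL$, both $p-p_0$ and $\mathsf H$ vanish on $t=0$. Since $p$ and $Q$ are holomorphic along $f$, on $t=0$ we have
\[ \del_{\bar\tau}(p-p_0)=-g_0\ol{f'},\qquad
\del_{\bar\tau}\mathsf H_{ab}=\bigl(-\Phi_{ab\bar c}+(\Gamma_0)^d_{ab}\Phi_{d\bar c}\bigr)\ol{(f')^c}=0. \]
For functions vanishing on that line, $\del_t=2\del_{\bar\tau}$ there. So Proposition~\ref{prop:flat}(iii) gives, uniformly in $f$,
\begin{equation}\label{eq:taylor}
\mathsf H=O(t^2)\ \text{ along }f,\qquad Z_t(f(t+is))=f'(is)+O(t).
\end{equation}

Let $O=Y$ in the K\"ahler case. In the Sasakian case let $O=\{r_1<r<r_2\}$ be a shell on which $\chi_t>0$ for small $t$. By (\ref{eq:taylor}) and Theorem~\ref{thm:leaves}, $\mathsf H=O(t^2)$ a.e. on the part of $O$ where $\rho_t>0$. On the rest of $O$ it is bounded, and the rest has measure $o(t)$ by Lemma~\ref{lem:nogap}. Hence $\db Z_t\to0$ in $L^1(O)$. On the cone $Z_t$ is invariant under dilations, so in both cases $\db Z_t\to0$ in $L^1_{loc}(Y)$.

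It follows that $Z$ is holomorphic, and so $\dot\phi_0$ is smooth. By the Bochner-Martinelli formula, $Z_t\to Z$ in $L^1_{loc}$. The marginals of $\nu$ have bounded density, so (\ref{eq:taylor}) gives $f'=Z\circ f$ on $t=0$ for a.e. $f$. Both sides are holomorphic, so $f'=Z\circ f$ on $\Sigma$.

On the cone, $Z$ commutes with dilations and with the Reeb flow. So in both cases $Z+\ol Z$ generates a one-parameter group $\gamma_t$ of $M$, which preserves the transversal holomorphic structure and, in the Sasakian case, $\xi$. The definition of $Z$ gives
\[ \iota_Z\omega^T=-i\db\dot\phi_0. \]
So $\del^\#\dot\phi_0$ is transversally holomorphic, and the Lie derivative of $\omega^T$ along $Z+\ol Z$ is $-dd^c\dot\phi_0$.

Since $\dot\phi$ is constant along the leaves, $\dot\phi_t\circ\gamma_t=\dot\phi_0$ a.e. on $M$, and hence everywhere. Thus $\phi$ is smooth, and
\[ \frac d{dt}\omega^T_{\phi_t}=\gamma_{-t}^*\,dd^c\dot\phi_0=\frac d{dt}\gamma_{-t}^*\omega^T. \]
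Therefore $\omega^T_{\phi_t}=\gamma_{-t}^*\omega^T>0$, which is (\ref{eq:hol-geo}).
\end{proof}

\subsection{Proofs of the main results}

We now prove Theorems~\ref{thm:main} and~\ref{thm:kahler}. If $\cM(\phi_t)$ is affine, the geodesic is holomorphic by Proposition~\ref{prop:final}. Conversely, along a holomorphic geodesic
\[ \frac d{dt}\cM(\phi_t)=-\int_M\dot\phi_t\,(S_{\phi_t}-\ol S)\,d\mu_t \]
is independent of $t$, as one sees by pulling back by $\gamma_t$. Finally, a convex function on $[0,1]$ which meets its chord at an interior point is affine. This gives the strict inequality.

We now prove Corollary~\ref{cor:slope}. By~\cite[\S~3.3]{vC15},
\[ \frac d{dt}\cM(\phi_t)\Big|_{0^+}\ge d\cM|_{\phi_0}(\dot\phi_0),\qquad\frac d{dt}\cM(\phi_t)\Big|_{1^-}\le d\cM|_{\phi_1}(\dot\phi_1), \]
and $d(\phi_0,\phi_1)=\|\dot\phi_0\|_{L^2(\mu_0)}$. For a convex function which is not affine, the slope of the chord lies strictly between the slopes at the ends. So the first assertion follows from Theorem~\ref{thm:main}. Under the hypothesis of the second, equality holds throughout in
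\[ \cM(\phi_1)-\cM(\phi_0)\ge-\int_M\dot\phi_0(S_{\phi_0}-\ol S)\,d\mu_0\ge-d(\phi_0,\phi_1)\Cal(\phi_0)^{1/2}. \]
The first equality makes the geodesic holomorphic, and $\dot\phi_0\ne0$ because $\phi_0\neq\phi_1$. The second makes $S_{\phi_0}-\ol S$ a multiple of $\dot\phi_0$. So $\del^\#S_{\phi_0}$ is transversally holomorphic, that is, $\phi_0$ is Sasaki-extremal. By (\ref{eq:hol-geo}), so is $\phi_1$.

We now prove Corollary~\ref{cor:unique}. By~\cite[\S~4.4]{vC15}, the two potentials are critical points of the relative K-energy, which differs from $\cM$ by a functional that is affine along the weak geodesic. The relative K-energy is therefore convex along the geodesic, with slope at least $0$ at $t=0$ and at most $0$ at $t=1$. So it is constant. Hence $\cM(\phi_t)$ is affine, and Theorem~\ref{thm:main} applies.

\begin{thebibliography}{99}

\bibitem{AgNi67}
S. Agmon and L. Nirenberg, \emph{Lower bounds and uniqueness theorems for solutions of differential equations in a Hilbert space}, Comm. Pure Appl. Math. \textbf{20} (1967), 207--229.

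\bibitem{AGS08}
L. Ambrosio, N. Gigli, and G. Savar\'e, \emph{Gradient flows in metric spaces and in the space of probability measures}, 2nd ed., Birkh\"auser, Basel, 2008.

\bibitem{BeBu79}
E. Bedford and D. Burns, \emph{Holomorphic mapping of annuli in $\C^n$ and the associated extremal function}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) \textbf{6} (1979), 381--414.

\bibitem{Ber19}
R. J. Berman, \emph{On the strict convexity of the K-energy}, Pure Appl. Math. Q. \textbf{15} (2019), 983--999.

\bibitem{BeBe17}
R. J. Berman and B. Berndtsson, \emph{Convexity of the K-energy on the space of K\"ahler metrics and uniqueness of extremal metrics}, J. Amer. Math. Soc. \textbf{30} (2017), 1165--1196.

\bibitem{BoGa08}
C. P. Boyer and K. Galicki, \emph{Sasakian geometry}, Oxford University Press, Oxford, 2008.

\bibitem{Che00}
X. X. Chen, \emph{The space of K\"ahler metrics}, J. Differential Geom. \textbf{56} (2000), 189--234.

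\bibitem{CLP16}
X. X. Chen, L. Li, and M. P\u{a}un, \emph{Approximation of weak geodesics and subharmonicity of Mabuchi energy}, arXiv:1409.7896.

\bibitem{CPZ15}
X. X. Chen, M. P\u{a}un, and Y. Zeng, \emph{On deformation of extremal metrics}, arXiv:1506.01290.

\bibitem{ChTi08}
X. X. Chen and G. Tian, \emph{Geometry of K\"ahler metrics and foliations by holomorphic discs}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{107} (2008), 1--107.

\bibitem{Chu21}
J. Chu, \emph{$C^{1,1}$ regularity of degenerate complex Monge-Amp\`ere equations and some applications}, Anal. PDE \textbf{14} (2021); arXiv:1807.06201.

\bibitem{CTW17}
J. Chu, V. Tosatti, and B. Weinkove, \emph{On the $C^{1,1}$ regularity of geodesics in the space of K\"ahler metrics}, Ann. PDE \textbf{3} (2017), Art. 15.

\bibitem{Don02}
S. K. Donaldson, \emph{Holomorphic discs and the complex Monge-Amp\`ere equation}, J. Symplectic Geom. \textbf{1} (2002), 171--196.

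\bibitem{Duj10}
R. Dujardin, \emph{Wermer examples and currents}, arXiv:0904.4179.

\bibitem{GuZh12}
P. Guan and X. Zhang, \emph{Regularity of the geodesic equation in the space of Sasakian metrics}, Adv. Math. \textbf{230} (2012), 321--371.

\bibitem{GuZh15}
Q. Guan and X. Zhou, \emph{A solution of an $L^2$ extension problem with an optimal estimate and applications}, Ann. of Math. (2) \textbf{181} (2015), 1139--1208.

\bibitem{GuSh26}
W. Guo and Z. Sheng, \emph{Branched covers and fiberwise degeneration along weak K\"ahler geodesics}, arXiv:2611.07451.

\bibitem{JiZh15}
X. Jin and X. Zhang, \emph{Uniqueness of constant scalar curvature Sasakian metrics}, arXiv:1509.06522.

\bibitem{Li22}
L. Li, \emph{Strict convexity of the Mabuchi functional for energy minimizers}, Ann. Fac. Sci. Toulouse Math. (6) \textbf{31} (2022), 1303--1321; numbering as in arXiv:1711.09717.

\bibitem{Li21}
L. Li, \emph{Approximation of weak geodesics and subharmonicity of Mabuchi energy, II: $\epsilon$-geodesics}, arXiv:2102.05277.

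\bibitem{McSa12}
D. McDuff and D. Salamon, \emph{$J$-holomorphic curves and symplectic topology}, 2nd ed., Amer. Math. Soc., Providence, RI, 2012.

\bibitem{PrSe86}
A. Pressley and G. Segal, \emph{Loop groups}, Oxford University Press, Oxford, 1986.

\bibitem{Sem92}
S. Semmes, \emph{Complex Monge-Amp\`ere and symplectic manifolds}, Amer. J. Math. \textbf{114} (1992), 495--550.

\bibitem{vC15}
C. van Coevering, \emph{Monge-Amp\`ere operators, energy functionals, and uniqueness of Sasaki-extremal metrics}, arXiv preprint, November 2015.

\bibitem{XiYa26}
X. Xiao and Q. Yao, \emph{Spatial degeneracy along weak geodesics in the space of K\"ahler potentials}, arXiv:2611.00744.

\bibitem{YaYo26}
Y. Yang and Z. You, \emph{Foliations and laminar currents for $C^2$ maximal plurisubharmonic functions}, arXiv:2610.28262.

\end{thebibliography}

\end{document}
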